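\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\cg}{conn.gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Irrationality of products and fibered powers]{Exponential growth of the degree of irrationality of products and fibered powers}
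\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}: Primary 14E08, Secondary 14E30, 14H10, 14H51}

\begin{abstract}
We show that the degree of irrationality of a product of $n$ curves of genus $\geq 2$ is at least $c^n$, for an absolute constant $c>1$. We also prove exponential growth for the powers of any variety of general type, for the fibered powers of any family of such varieties with maximal variation, and for the moduli spaces $M_{g,n}$ with $g\geq 3$ fixed. The bounds hold already for the connecting gonality. The proof uses basis type divisors and adjunction to log canonical centers.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

This paper is concerned with how far a product of many complex varieties of general type is from being rational. The {\it degree of irrationality} $\irr(X)$ of a variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$. The {\it connecting gonality} $\cg(X)$ is the least $k$ such that two general points of $X$ lie on an irreducible curve whose normalization has gonality $\leq k$. Both are birational invariants, and pulling back lines shows that $\cg(X)\leq\irr(X)$. We refer to \cite{BDELU,CM2} for background.

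If $C_1,\ldots,C_n$ are curves of genus $\geq 2$, the product of their gonal maps gives
\[ \irr(C_1\times\cdots\times C_n)\leq \gon(C_1)\cdots\gon(C_n). \]
One expects this exponential behaviour to be the true one, but the lower bounds we know of in the literature are at most linear in $n$. The degree of irrationality of the product is at least $\max\gon(C_a)$ by Moh and Heinzer \cite{MH}, and at least $n+1$ by Alzati and Pirola \cite{AP}. For two factors much more is known: Chen and Martin \cite{CM1} proved that the upper bound is attained for two hyperelliptic curves, and for most pairs of curves whose genera are large compared to their gonalities. Multiplicative bounds have also been obtained, by degeneration, for general complete intersections of large degrees \cite{CCZ}.

Most lower bounds come from Mumford's trace argument \cite{Mum}, which shows that the fibers of a map to projective space are not separated by canonical forms. In its usual form \cite{BDELU} this bounds the gonality of all curves covering $X$. But a product is covered by copies of a single factor, so a bound of this kind cannot grow with $n$.

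In this paper we determine the order of growth. Our main result, Theorem \ref{thm:main}, implies that there is an absolute constant $c>1$ with the following property: {\it an irreducible curve through a very general point of $C_1\times\cdots\times C_n$ that dominates each factor has gonality at least $c^n$}. In particular (Corollary \ref{cor:curves}),
\[ \irr(C_1\times\cdots\times C_n)\;\geq\;\cg(C_1\times\cdots\times C_n)\;\geq\; c^n \]
for arbitrary curves of genus $\geq 2$. The theorem also applies to the powers $Y^n$ of any variety of general type, and to the fibered powers of any family of varieties of general type with maximal variation. In all these cases both invariants lie between two exponential functions of $n$ (Corollary \ref{cor:powers}). This complements the theorems of Caporaso, Harris and Mazur \cite{CHM} and Abramovich \cite{Abr}, according to which high fibered powers of such a family are of general type. As a special case, $\irr(M_{g,n})$ grows exponentially in $n$ for each fixed $g\geq 3$ (Corollary \ref{cor:mgn}). The corresponding question for $M_g$ as $g$ grows is raised in \cite[Problem 4.4]{BDELU}, and we have nothing to say about it.

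Here is the idea of the proof. Embed the product $X$ in a product $P$ of projective spaces, and let $\Gamma\subset P\times\PP^1$ be the graph of a pencil of subexponential degree. We construct a log canonical divisor $D$ on $P\times\PP^1$ such that $K+D$ has almost degree zero on $\Gamma$, while the multiplicity of $D$ along $\Gamma$ is almost as large as log canonicity allows. Small multiples of the equations of $X$ then suffice to push a log canonical center through $\Gamma$ into $X\times\PP^1$. By adjunction the canonical class of this center is small, which is impossible for a subvariety through a very general point of $X$.

The ingredients have well-known sources. The divisor $D$ is a basis type divisor in the sense of Fujita and Odaka \cite{FO}, cf. also \cite{BJ}. Its multiplicity is estimated by the law of large numbers, as in diophantine approximation \cite{FW}. Cutting down log canonical centers while keeping track of the remaining discrepancy goes back to Angehrn--Siu \cite{AS} and Helmke \cite{Hel}. Finally, the principle that equations of low degree force Cayley--Bacharach sets to be exponentially large appears in the conjectures of Eisenbud, Green and Harris \cite{EGH}. A proof of their conjecture on Hilbert functions is given in the recent preprint \cite{OAI}, which we do not use.

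Section \ref{sec:deg} contains the standing assumptions, the adjunction inequality we need (Proposition \ref{prop:adj}) and the examples to which the assumptions apply. In Section \ref{sec:main} we construct $D$ in Proposition \ref{prop:div}, derive an inequality for covers of an arbitrary base curve in Proposition \ref{prop:rel}, and prove Theorem \ref{thm:main}. In Section \ref{sec:rem} we discuss the hypotheses and make the constant explicit when the canonical class is large.

\section{Degree bounds and examples} \label{sec:deg}

We work over $\CC$, and varieties are irreducible. Let $P=\PP^{r_1}\times\cdots\times\PP^{r_n}$, with all $r_a\geq 1$, and let $X\subset P$ be a closed subvariety. For $I\subset\{1,\ldots,n\}$ we write $P_I=\prod_{a\in I}\PP^{r_a}$, and we denote by $X_I$ and $x_I$ the images in $P_I$ of $X$ and of a point $x$. We let $H_a$ be the hyperplane class of the $a$th factor and set $H_I=\sum_{a\in I}H_a$. Pullbacks of divisors are often denoted by the same letters.

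Our standing assumptions involve positive integers $e,n_0$ and a rational number $\kappa>0$:
\begin{equation} \label{eq:ass}
\parbox{0.86\textwidth}{$n\geq n_0$, and for every $I$ with $|I|\geq n_0$,\\[2pt]
(a) $X_I$ is an irreducible component of the zero locus of a finite set $\Phi_I$ of nonzero multihomogeneous forms of total degree $\leq e$ on $P_I$;\\[2pt]
(b) $K_{Z_I}-\kappa H_I$ is pseudoeffective on a resolution $Z_I\to X_I$.}
\end{equation}

Fix a countable algebraically closed field $\Bbbk\subset\CC$ over which all these data are defined. We call $x\in X$ {\it very general} if it lies on no proper closed subset of $X$ defined over $\Bbbk$. If $|I|\geq n_0$, then $X_I\subset P_I$ again satisfies \eqref{eq:ass}, with the same constants, and $x_I$ is very general in $X_I$. In particular, $X_I$ is the only component of the zero locus of $\Phi_I$ through $x_I$.

We begin with a standard observation.

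\begin{lemma} \label{lemma:general}
Assume \eqref{eq:ass}, let $x\in X$ be very general and let $|I|\geq n_0$. Let $W$ be a smooth projective variety with a morphism $W\to X_I$ that is generically finite onto its image. If the image contains $x_I$, then $K_W-\kappa H_I$ is pseudoeffective.
\end{lemma}

\begin{proof}
The resolution $Z=Z_I\to X_I$ is an isomorphism near $x_I$. Since pseudoeffectivity is preserved by pushforward, we may blow up $W$ and assume that it maps to $Z$. Let $A$ be an ample divisor on $Z$ defined over $\Bbbk$. For rational $\epsilon>0$, the class $K_Z-\kappa H_I+\epsilon A$ is represented by an effective $\QQ$-divisor defined over $\Bbbk$, and this divisor misses $x_I$. Hence the pullback of $K_Z-\kappa H_I$ to $W$ is pseudoeffective.

Now spread out $W\to Z$ to a smooth family $\mathcal W\to T$ of varieties over $\Bbbk$ with a morphism $\mathcal W\to Z$, so that $W$ is a geometric generic fiber. This morphism is dominant, as its image contains $x_I$. By generic smoothness, the trivial normal bundle of $W$ in $\mathcal W$ generically generates the cokernel of $T_W\to T_Z|_W$. Taking determinants, we find that $K_W-K_Z|_W$ is effective.
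\end{proof}

The lemma says nothing about the degree of $K_W$ on a given curve in $W$. To obtain such information we use pairs.

By a {\it pair} $(Y,\Delta)$ we mean a normal projective variety with an effective $\QQ$-divisor such that $K_Y+\Delta$ is $\QQ$-Cartier. Let $\psi:Y\to T$ be a morphism and $\eta\in T$ a point, not necessarily closed. We say that the pair is {\it lc over $\eta$} if it is log canonical on the preimage of a neighborhood of $\eta$. In that case, an {\it lc place over $\eta$} is a prime divisor over $Y$ with log discrepancy zero whose center $V\subset Y$ satisfies $\eta\in\psi(V)$.

Suppose that $(Y,\Delta)$ is lc over $\eta$ and that $G\geq 0$ is $\QQ$-Cartier with $\eta\in\psi(\Supp G)$. Computing on a log resolution, one sees that there is a largest $c\geq 0$ for which $(Y,\Delta+cG)$ is lc over $\eta$. It is rational, and $(Y,\Delta+cG)$ has an lc place over $\eta$ with center in $\Supp G$. We call $c$ the {\it threshold of $G$ over $\eta$}.

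\begin{lemma} \label{lemma:restrict}
Let $(Y,\Delta)$ be lc over $\eta$, and let $V$ be the center of an lc place over $\eta$. Then there are a pair $(S,\Delta_S)$ with $\dim S<\dim Y$ and a morphism $j:S\to Y$ with image $V$, such that $K_S+\Delta_S\sim_{\QQ}j^*(K_Y+\Delta)$ and $(S,\Delta_S)$ is lc over $\eta$.
\end{lemma}

\begin{proof}
Take a dlt blow-up $\pi:Y'\to Y$, cf. \cite[Thm. 2.10]{FH}. Thus
\[ \pi^*(K_Y+\Delta)=K_{Y'}+\Delta'+\Delta'', \]
where $(Y',\Delta')$ is a $\QQ$-factorial dlt pair and $\Delta''\geq 0$ is supported on divisors of negative log discrepancy for $(Y,\Delta)$. The image of $\Supp\Delta''$ in $T$ does not contain $\eta$. Therefore the center $S\subset Y'$ of the given place is not contained in $\Supp\Delta''$, and it is an lc center of $(Y',\Delta')$. By \cite[Thms. 4.16 and 4.19]{Kol2}, $S$ is normal and $(K_{Y'}+\Delta')|_S\sim_{\QQ}K_S+\Delta'_S$ for a dlt pair $(S,\Delta'_S)$. Set $\Delta_S=\Delta'_S+\Delta''|_S$.
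\end{proof}

We will need two more known results.

\begin{prop} \label{prop:known}
Let $(Y,\Delta)$ be a pair and $f:Y\to W$ a surjective morphism with connected fibers onto a normal projective variety. Suppose that $K_Y+\Delta\sim_{\QQ}f^*L$ for a $\QQ$-Cartier divisor $L$, and that $(Y,\Delta)$ is lc over a point $\eta\in W$.
\begin{itemize}
\item[(a)] There is a resolution $\rho:W'\to W$ such that $\rho^*L\sim_{\QQ}K_{W'}+\Delta'+M$, with $M$ nef and $\rho_*\Delta'\geq 0$.
\item[(b)] If $V_1$ and $V_2$ are centers of lc places over $\eta$, then there is an lc place over $\eta$ whose center $V$ satisfies $f(V)\subset f(V_1)\cap f(V_2)$.
\end{itemize}
\end{prop}

\begin{proof}
The pair is lc over the generic point of $W$, so (a) is the canonical bundle formula of Kawamata and Ambro \cite{Kaw,Amb} in its log canonical form, cf. \cite[Thm. 3.6]{FG} or \cite[\S 3.4 and Thm. 3.6]{Bir}. For (b), restrict to a neighborhood of $\eta$ over which the pair is lc. There, every component of $f(V_1)\cap f(V_2)$ is the image of an lc center, by \cite[Thm. 1.7]{KK}.
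\end{proof}

In the sequel $B$ denotes a smooth projective curve and $F$ the class of a point of $B$.

\begin{prop} \label{prop:adj}
Assume \eqref{eq:ass}, let $x\in X$ be very general and let $|I|\geq n_0$. Let $\Gamma\subset X_I\times B$ be an irreducible curve, with generic point $\eta$, whose image in $X_I$ contains $x_I$. Let $(Y,\Delta)$ be a pair and $\psi:Y\to X_I\times B$ a morphism such that $\Gamma\subset\psi(Y)$, the pair is lc over $\eta$, and $K_Y+\Delta\sim_{\QQ}\psi^*L$ for a $\QQ$-Cartier divisor $L$.

Then $\kappa H_I\cdot\Gamma\leq(L+2F)\cdot\Gamma$.
\end{prop}

\begin{proof}
Set $\Lambda=L+2F-\kappa H_I$. Suppose that $\Lambda\cdot\Gamma<0$, and choose such a counterexample with $\dim Y$ minimal. Pick an ample $\QQ$-divisor $A$ on $X_I\times B$ so small that $(\Lambda+A)\cdot\Gamma<0$. Let $f:Y\to W$ be the first map in the Stein factorization of $\psi$, and let $\rho:W'\to W$, $\Delta'$ and $M$ be as in Proposition \ref{prop:known}(a).

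We claim that $K_{W'}+2F-\kappa H_I$ is pseudoeffective. Let $W_1$ be the image of $W'$ in $X_I$, which contains $x_I$. If $W'\to W_1$ is generically finite, the claim follows from Lemma \ref{lemma:general}. Otherwise $W'$ is generically finite over $W_1\times B$. Then the claim follows from the same lemma applied to a resolution of $W_1$, the ramification formula, and the inequality $\deg K_B\geq -2$.

The negative part $\Delta'_-$ of $\Delta'$ is $\rho$-exceptional. By the claim $\rho^*\Lambda+\Delta'_-$ is pseudoeffective, so that $\rho^*(\Lambda+A)+\Delta'_-$ is big. Pushing forward, we obtain an effective $\QQ$-divisor $G\sim_{\QQ}\Lambda+A$ on $W$. It has negative degree on a curve in $W$ lying over $\Gamma$, and so it contains that curve.

Let $c\geq 0$ be the threshold of $f^*G$ over $\eta$. Lemma \ref{lemma:restrict}, applied to $(Y,\Delta+cf^*G)$, yields a pair of smaller dimension that satisfies all our hypotheses with $L$ replaced by $L+c(\Lambda+A)$. Since $(\Lambda+c(\Lambda+A))\cdot\Gamma<0$, this contradicts the minimality of $\dim Y$.
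\end{proof}

We now turn to the varieties satisfying \eqref{eq:ass}. What matters is that the three constants do not depend on $n$.

\begin{exa} \label{exa:curves}
Let $C_1,\ldots,C_n$ be smooth projective curves of genus $\geq 2$, each embedded by its tricanonical system. A curve of genus $g$ embedded by a complete linear system of degree $\geq 2g+2$ is cut out by quadrics \cite{SD}, and $6g-6\geq 2g+2$. Hence $X=C_1\times\cdots\times C_n$ satisfies \eqref{eq:ass} with
\[ e=2,\qquad \kappa=\tfrac13,\qquad n_0=1, \]
whatever the genera are.
\end{exa}

\begin{exa} \label{exa:powers}
Let $Y\subset\PP^r$ be a smooth projective variety of general type and of positive dimension, with hyperplane class $H$. Then $Y^n$ satisfies \eqref{eq:ass} with $n_0=1$. For $e$ we take the largest degree in a system of equations of $Y$, and for $\kappa$ any positive rational number such that $K_Y-\kappa H$ is big.
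\end{exa}

\begin{exa} \label{exa:fibered}
More generally, let $Y\to T$ be a surjective morphism of smooth projective varieties with connected fibers. Suppose that the general fiber is of general type and of positive dimension, and that the family has maximal variation. Denote by $Y^{(n)}$ the component of the $n$th fibered power that dominates $T$. An embedding $Y\subset\PP^r$, with hyperplane class $H$, gives $X=Y^{(n)}\subset(\PP^r)^n$, and $X_I=Y^{(m)}$ with $m=|I|$. The fibered power is cut out by the equations of $Y\subset\PP^r$ and of $Y\times_TY\subset\PP^r\times\PP^r$, so (a) holds with $e$ independent of $n$.

For (b) we follow the method of \cite{CHM,Abr}. By \cite{AK} there is a generically finite morphism $T'\to T$ from a smooth projective variety over which the family has a weakly semistable model $Y'\to T'$, with a generically finite morphism $Y'\to Y$. The fibered powers of $Y'$ over $T'$ have rational Gorenstein, hence canonical, singularities \cite[\S 6]{AK}. Moreover $K_{Y'/T'}$ is big, because the variation is maximal \cite{Kol1,Vie}. Let $\Theta$ be an effective divisor on $T$ over whose complement $T'\to T$ is finite and \'etale. Choose rational numbers $\kappa,b>0$ such that
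\[ K_{Y'/T'}-2\kappa H\qquad\text{and}\qquad bH+K_{T'}-\Theta \]
are big on $Y'$.

Let $Z$ be a resolution of $Y^{(m)}$, and let $Z'$ be a resolution of the $m$th fibered power of $Y'$ that admits a morphism $\mu:Z'\to Z$. The divisor $K_{Z'}$ is the sum of $K_{T'}$, the $m$ pullbacks of $K_{Y'/T'}$, and an effective divisor. Therefore
\[ K_{Z'}-\Theta-(2\kappa-b/m)H_I \]
is pseudoeffective. Write $K_{Z'}=\mu^*K_Z+R$. A component of $R$ that is not contracted by $\mu$ has coefficient $i-1$ in $R$, where $i\geq2$ is its ramification index. It lies over $\Supp\Theta$, so its coefficient in the pullback of $\Theta$ is at least $i$. Thus $\mu_*(\Theta-R)\geq 0$, and pushing forward we see that $K_Z-(2\kappa-b/m)H_I$ is pseudoeffective. Hence (b) holds with any integer $n_0\geq b/\kappa$.
\end{exa}

\section{An exponential bound for the gonality} \label{sec:main}

Let $r=\dim P$, let $U=H^0(P,-K_P)$ be the space of forms of multidegree $(r_1+1,\ldots,r_n+1)$, and let $N=\dim U$. The next lemma expresses the K-semistability of $P$ in the language of \cite{FO,BJ}. We include a proof, which uses a basis adapted to two filtrations as in \cite{AZ}.

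\begin{lemma} \label{lemma:basis}
For every basis $s_1,\ldots,s_N$ of $U$, the pair $(P,\frac1N\sum\dv s_j)$ is log canonical.
\end{lemma}

\begin{proof}
Let $E$ be a prime divisor over $P$. The order of vanishing along $E$ defines a filtration of $U$, and the sum of the orders of the members of a basis is largest when the basis is adapted to this filtration. So it suffices to prove the lemma for one adapted basis.

Choose a one-parameter subgroup of the diagonal torus that acts on the monomials in $U$ with distinct weights, and consider the flag formed by the spans of the monomials of weight $\geq w$. Any two filtrations of a vector space have a common adapted basis. The members of such a basis have pairwise distinct monomials of lowest weight. Hence the one-parameter subgroup degenerates $\frac1N\sum\dv s_j$ to the average of the divisors of all monomials. Each variable has average exponent $1$, so this limit is the reduced toric boundary, which is log canonical. We conclude by the semicontinuity of log canonical thresholds, cf. \cite[\S 9.5.D]{Laz}.
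\end{proof}

Single out one variable in each of the $n$ factors of $P$. For a monomial in $U$, let $\xi$ be the sum of the exponents of these $n$ variables. At the point where all the other variables vanish, the monomial vanishes to order $r+n-\xi$. We regard $\xi$ as a random variable, with the uniform distribution on the $N$ monomials, and for $\epsilon>0$ we set
\[ \theta=\EE\bigl[\xi^2\cdot\mathbf 1_{\xi>(1+\epsilon)n}\bigr]. \]

\begin{lemma} \label{lemma:tail}
For $0<u<1$ we have $\EE[(1+u)^\xi]\leq(1-u)^{-n}$. Consequently $\theta\leq C_0q^n$, where $C_0>0$ and $0<q<1$ depend only on $\epsilon$.
\end{lemma}

\begin{proof}
The exponents in different factors are independent, so for the first assertion we may take $n=1$. Then $N=\binom{2r+1}{r}$. The sum of $\binom{\xi}{j}$ over all monomials is the coefficient of $z^{r+1}$ in $z^j(1-z)^{-r-j-1}$, which is $\binom{2r+1}{r+j}\leq N$. Thus $\EE[(1+u)^\xi]\leq\sum_j u^j$.

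For the second assertion, choose $0<u<u'<1$ with
\[ q:=(1-u')^{-1}(1+u)^{-1-\epsilon}<1. \]
This is possible with $u$ small and $u'$ close to $u$. Choose $C_0$ such that $t^2(1+u)^t\leq C_0(1+u')^t$ for all $t\geq0$. Then $\theta\leq C_0(1+u)^{-(1+\epsilon)n}\,\EE[(1+u')^\xi]\leq C_0q^n$.
\end{proof}

A curve in $P\times B$ has codimension $r$, so a divisor that is log canonical at its generic point has multiplicity at most $r$ along it. The next result shows that one can come close to this value at little cost.

\begin{prop} \label{prop:div}
Let $B$ have genus $g$, and let $\Gamma\subset P\times B$ be an irreducible curve of degree $k\geq1$ over $B$. Suppose that $H_a\cdot\Gamma\leq kh$ for all $a$, and let $\epsilon>0$. Then there is an effective $\QQ$-divisor $D$ on $P\times B$ such that
\begin{itemize}
\item[(a)] $D\sim_{\QQ}-K_P+\tau$, for a $\QQ$-divisor $\tau$ on $B$ with $\deg\tau\leq 2g+k\theta h$;
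\item[(b)] $(P\times B,D)$ is lc over the generic point of $B$;
\item[(c)] $\mult_\Gamma D\geq r-\epsilon n-k\theta$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\widetilde\Gamma$ be the normalization of $\Gamma$ and $f:\widetilde\Gamma\to B$ the projection. For an integer $t$, let $\cU_t\subset U\otimes\OO_{\widetilde\Gamma}$ be the subbundle whose fiber at $p$ consists of the forms vanishing to order $\geq r+n-t$ at the image of $p$ in $P$. Let $\mathcal M_a$ be the kernel of the evaluation map $\OO_{\widetilde\Gamma}^{\,r_a+1}\to\OO_{\widetilde\Gamma}(H_a)$. Then
\[ \cU_t/\cU_{t-1}\simeq\bigoplus_{i_1+\cdots+i_n=t}\;\bigotimes_{a=1}^n\bigl(\Sym^{r_a+1-i_a}\mathcal M_a\bigr)(i_aH_a), \]
where $0\leq i_a\leq r_a+1$. This bundle has rank $N\Pr(\xi=t)$, and it embeds in a direct sum of line bundles of degree $\leq tkh$.

It follows that every nonzero subsheaf of $f_*(\cU_t/\cU_{t-1})$ has slope $\leq th$. Indeed, the maximal destabilizing subsheaf of this direct image pulls back to a semistable bundle on $\widetilde\Gamma$, with $k$ times the slope, which maps nontrivially to one of those line bundles.

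Now let
\[ \cE_t=\ker\bigl(U\otimes\OO_B\longrightarrow f_*((U\otimes\OO_{\widetilde\Gamma})/\cU_t)\bigr). \]
These subbundles increase with $t$, and $\cE_t=U\otimes\OO_B$ for $t\geq r+n$. The quotient $(U\otimes\OO_B)/\cE_t$ has a filtration whose graded pieces are subsheaves of the bundles $f_*(\cU_s/\cU_{s-1})$ with $s>t$. Hence
\begin{equation} \label{eq:Et}
N-\rk\cE_t\leq kN\Pr(\xi>t),\qquad -\deg\cE_t\leq kNh\,\EE[\xi\cdot\mathbf 1_{\xi>t}].
\end{equation}

The Harder--Narasimhan slopes of $\cE_t$, counted with multiplicities, are nonpositive numbers $-\nu_j$ with $\sum\nu_j=-\deg\cE_t$. A bundle on $B$ all of whose slopes exceed $2g-1$ is globally generated. Applying this to twists of the steps of the Harder--Narasimhan filtration, we get a basis of the generic fiber of $\cE_t$ consisting of sections of bundles $\cE_t(A_j)$, where the $A_j$ are divisors of degree $\lfloor 2g+\nu_j\rfloor$.

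Set $t_0=\lfloor(1+\epsilon)n\rfloor$. Start with such a basis for $\cE_{t_0}$, complete it to a basis for $\cE_{t_0+1}$ by members of the basis chosen for that bundle, and continue in this way. We end up with sections $s_j\in H^0(B,\cE_{t_j}(A_j))$, for $j=1,\ldots,N$, which generically form a basis of $U\otimes\OO_B$. Here $t_j\geq t_0$ is the stage at which $s_j$ was added. Summing \eqref{eq:Et} over $t\geq t_0$ gives
\[ \sum_j(t_j-t_0)=\sum_{t\geq t_0}(N-\rk\cE_t)\leq kN\theta \]
and
\[ \sum_j\deg A_j\leq 2gN-\sum_{t\geq t_0}\deg\cE_t\leq 2gN+kN\theta h. \]

Each $s_j$ defines a divisor $D_j\in|-K_P+A_j|$ on $P\times B$. As $\Gamma$ is generically \'etale over $B$, we have $\mult_\Gamma D_j\geq r+n-t_j$. So $D=\frac1N\sum D_j$ satisfies (a) and (c). Its restriction to a general fiber $P\times\{b\}$ is log canonical by Lemma \ref{lemma:basis}, and this gives (b).
\end{proof}

We next add equations of $X$ to $D$. The degrees $H_a\cdot\Gamma$ may be of very different sizes, and for this reason we treat the factors one at a time, in order of increasing degree.

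\begin{prop} \label{prop:rel}
Assume \eqref{eq:ass}. Let $B$ have genus $g$, and let $\Gamma\subset X\times B$ be an irreducible curve of degree $k\geq 1$ over $B$ whose image in $X$ contains a very general point. Set $h_a=(H_a\cdot\Gamma)/k$, and suppose that $0<h_1\leq\cdots\leq h_n$.

Then, for every $\epsilon>0$,
\begin{equation} \label{eq:rel}
\kappa(n-n_0+1)\leq e(\epsilon n+k\theta)+\frac{4g+k\theta h_n}{h_1}.
\end{equation}
\end{prop}

\begin{proof}
Let $x$ be the very general point. Write $[m]=\{1,\ldots,m\}$, let $\pi_m:P\times B\to P_{[m]}\times B$ be the projection, and let $\eta_m$ be the generic point of the curve $\pi_m(\Gamma)$. Let $D_{n_0-1}$ be the divisor $D$ given by Proposition \ref{prop:div} with $h=h_n$.

For $m=n_0,\ldots,n$ we define a divisor $D_m$ such that $(P\times B,D_m)$ is lc over $\eta_m$. By induction $(P\times B,D_{m-1})$ is lc over $\eta_{m-1}$, hence over $\eta_m$. Run through the forms $\varphi\in\Phi_{[m]}$ in some order, and each time add $c_\varphi\dv\varphi$ to the current divisor, where $c_\varphi\geq0$ is the threshold of $\dv\varphi$ over $\eta_m$. The result is
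\[ D_m=D_{m-1}+\sum_{\varphi\in\Phi_{[m]}}c_\varphi\dv\varphi,\qquad\text{and we set}\qquad\gamma_m=\sum_{\varphi\in\Phi_{[m]}}c_\varphi. \]

The last pair is log canonical at the generic point of $\Gamma$, so $\mult_\Gamma D_n\leq r$. All the forms $\varphi$ vanish on $\Gamma$. By Proposition \ref{prop:div}(c) we therefore have
\begin{equation} \label{eq:upper}
\sum_{m=n_0}^n\gamma_m\leq\epsilon n+k\theta.
\end{equation}

To bound this sum from below, fix $m$. For each $\varphi\in\Phi_{[m]}$, adding $c_\varphi\dv\varphi$ produced an lc place over $\eta_m$ with center in $\dv\varphi$. It is still an lc place for $D_m$, since its log discrepancy can only decrease and the pair stays lc over $\eta_m$. Furthermore,
\[ K_{P\times B}+D_m\sim_{\QQ}\pi_m^*L_m,\qquad L_m=K_B+\tau+\sum_{a=n_0}^m\sum_{\varphi\in\Phi_{[a]}}c_\varphi\dv\varphi. \]
By repeated use of Proposition \ref{prop:known}(b), there is an lc place over $\eta_m$ with center $V$ such that all forms in $\Phi_{[m]}$ vanish on $\pi_m(V)$. The image of $V$ in $P_{[m]}$ is irreducible and contains $x_{[m]}$, whence $\pi_m(V)\subset X_{[m]}\times B$.

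Apply Proposition \ref{prop:adj} to the curve $\pi_m(\Gamma)$ and to the pair $(S,\Delta_S)$ that Lemma \ref{lemma:restrict} associates with $V$. By the projection formula we get $\kappa H_{[m]}\cdot\Gamma\leq(L_m+2F)\cdot\Gamma$. For $\varphi\in\Phi_{[a]}$ we have $\dv\varphi\cdot\Gamma\leq ekh_a$. Dividing by $k$, we obtain
\[ \kappa\sum_{a=1}^mh_a\leq\beta+e\sum_{a=n_0}^m\gamma_ah_a,\qquad\text{where}\quad\beta=4g+k\theta h_n. \]
Thus the partial sums $\sigma_m=\sum_{a=n_0}^m(\kappa-e\gamma_a)h_a$ are all at most $\beta$. Since $1/h_a$ is nonincreasing, summation by parts yields
\[ \sum_{a=n_0}^n(\kappa-e\gamma_a)=\sum_{m=n_0}^{n-1}\sigma_m\Bigl(\frac1{h_m}-\frac1{h_{m+1}}\Bigr)+\frac{\sigma_n}{h_n}\leq\frac{\beta}{h_{n_0}}\leq\frac{\beta}{h_1}. \]
Together with \eqref{eq:upper}, this proves \eqref{eq:rel}.
\end{proof}

For $B=\PP^1$ and small $\epsilon$, the proposition shows that $kh_n/h_1$ is exponentially large in $n$. To get rid of the ratio $h_n/h_1$ we factor the pencil through intermediate curves. This is why base curves of positive genus were allowed.

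\begin{thm} \label{thm:main}
There is a constant $c>1$, depending only on $e$, $\kappa$ and $n_0$, with the following property. Assume \eqref{eq:ass}, and let $\Gamma\subset X$ be an irreducible curve through a very general point such that $H_a\cdot\Gamma>0$ for all $a$.

Then the normalization of $\Gamma$ has gonality at least $c^{\,n-n_0+1}$.
\end{thm}

\begin{proof}
Let $\widetilde\Gamma$ be the normalization and $t$ a rational function of degree $k\geq 1$ on it. Set $d_a=H_a\cdot\Gamma$, and order the factors so that $d_1\leq\cdots\leq d_n$. Set $\lambda=\max\{1,2/\kappa\}$.

For $0\leq m\leq n$, let $B_m$ be the smooth projective curve whose function field is generated by $t$ and the affine coordinates of the first $m$ factors. We get a tower
\[ \widetilde\Gamma=B_n\longrightarrow B_{n-1}\longrightarrow\cdots\longrightarrow B_0=\PP^1. \]
Let $k_m$ be the degree of $B_m\to B_{m-1}$, let $\ell_m$ be the degree of $\widetilde\Gamma\to B_m$, and set $\delta_m=\ell_m\,g(B_m)$. Thus $k=k_1\cdots k_n$ and $\delta_0=0$.

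The field $\CC(B_m)$ is generated over $\CC(B_{m-1})$ by a general linear combination of the affine coordinates of the $m$th factor. This is a nonconstant function of degree $\leq d_m/\ell_m$ on $B_m$. The Castelnuovo--Severi inequality \cite[VIII, Ex. C-1]{ACGH} gives
\begin{equation} \label{eq:CS}
\delta_m\leq\delta_{m-1}+(k_m-1)d_m.
\end{equation}
On the other hand, for $m\geq n_0$, Lemma \ref{lemma:general} applied to $B_m\to X_{[m]}$ gives $2g(B_m)-2\geq\kappa d_m/\ell_m$. Hence
\begin{equation} \label{eq:low}
d_m<\lambda\delta_m\qquad\text{for } m\geq n_0.
\end{equation}

Call $m$ a {\it break} if $d_m\geq\lambda\delta_{m-1}$. The index $1$ is a break, so $\{1,\ldots,n\}$ is a disjoint union of intervals $I=\{p,\ldots,p'\}$ in which $p$ is the only break. Fix such an interval, and set $\nu=|I|$ and $k_I=k_p\cdots k_{p'}$.

By \eqref{eq:CS} we have
\[ \lambda\delta_p\leq d_p\bigl(1+\lambda(k_p-1)\bigr),\qquad \delta_m\leq\delta_{m-1}\bigl(1+\lambda(k_m-1)\bigr)\quad\text{for } p<m\leq p'. \]
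Since $1+\lambda(k_m-1)\leq k_m^\lambda$, it follows that $\lambda\delta_m\leq d_pk_I^\lambda$ for all $m\in I$. If $p'>p$, then $d_{p'}<\lambda\delta_{p'-1}$. So in all cases
\[ d_{p'}/d_p\leq k_I^\lambda. \]

Suppose that $\nu\geq n_0$. The image of $\widetilde\Gamma$ in $X_I\times B_{p-1}$ is birational to $B_{p'}$ and has degree $k_I$ over $B_{p-1}$. We apply Proposition \ref{prop:rel} to this curve and to $X_I\subset P_I$, with $\epsilon=\kappa/(2e)$. Here $h_a=d_a/\ell_{p-1}$, so that $g(B_{p-1})/h_p=\delta_{p-1}/d_p\leq1$. Writing $\theta_I$ for the number $\theta$ attached to $P_I$, we obtain
\begin{equation} \label{eq:interval}
\kappa\Bigl(\frac\nu2-n_0+1\Bigr)\leq 4+(e+1)\,k_I^{\lambda+1}\,\theta_I.
\end{equation}
If $\nu\geq2n_0+10/\kappa$, the left hand side is at least $5$, and Lemma \ref{lemma:tail} gives
\[ 1\leq(e+1)C_0\,k_I^{\lambda+1}q^\nu. \]
Consequently there is a constant $C_1>0$, depending only on $e$, $\kappa$ and $n_0$, such that $\nu\leq C_1\log k_I$ for every interval with $k_I\geq2$, long or short.

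If $k_I=1$, then $\delta_p=\delta_{p-1}$, so $d_p\geq\lambda\delta_p$. By \eqref{eq:low} this forces $p<n_0$. It also shows that $p+1$ is a break, so that $I=\{p\}$. Hence the intervals with $k_I=1$ contain at most $n_0-1$ indices in total. Summing over the remaining intervals, we find $n-n_0+1\leq C_1\log k$.
\end{proof}

\begin{cor} \label{cor:curves}
There is an absolute constant $c>1$ such that, for all smooth projective curves $C_1,\ldots,C_n$ of genus $\geq2$,
\[ \irr(C_1\times\cdots\times C_n)\geq\cg(C_1\times\cdots\times C_n)\geq c^n. \]
The same bounds hold for every variety that admits a dominant rational map to $C_1\times\cdots\times C_n$.
\end{cor}

\begin{proof}
An irreducible curve joining a very general point to a second general point dominates every factor. So the first assertion follows from Theorem \ref{thm:main} and Example \ref{exa:curves}. The second follows because the gonality of a curve is at least that of any curve it dominates.
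\end{proof}

\begin{cor} \label{cor:powers}
{\rm (a)} For every variety $Y$ of general type and of positive dimension there is a $c>1$ such that, for all $n\geq1$,
\[ c^n\leq\cg(Y^n)\leq\irr(Y^n)\leq\irr(Y)^n. \]

{\rm (b)} For every family $Y\to T$ as in Example \ref{exa:fibered} there are constants $C>c>1$ such that, for all large $n$,
\[ c^n\leq\cg(Y^{(n)})\leq\irr(Y^{(n)})\leq C^n. \]
\end{cor}

\begin{proof}
The lower bounds follow in the same way from Examples \ref{exa:powers} and \ref{exa:fibered}, after decreasing $c$ in case (b). The upper bound in (a) is clear. For the one in (b), choose a generically finite dominant rational map $Y\dashrightarrow T\times\PP^d$ over $T$, say of degree $\gamma$. Then $\irr(Y^{(n)})\leq\gamma^n\irr(T)$.
\end{proof}

\begin{cor} \label{cor:mgn}
For every $g\geq3$ there are constants $C>c>1$ such that, for all large $n$,
\[ c^n\leq\cg(M_{g,n})\leq\irr(M_{g,n})\leq C^n. \]
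Moreover, every irreducible curve through a very general point of $M_{g,n}$ that is not contracted in $M_g$ has gonality at least $c^n$.
\end{cor}

\begin{proof}
Let $Y\to T$ be a smooth projective model of $M_{g,1}\to M_g$. A general curve of genus $g$ has no nontrivial automorphisms. Hence this is a family of curves of genus $g$ with maximal variation, and $Y^{(n)}$ is birational to $M_{g,n}$. So Corollary \ref{cor:powers}(b) applies. A curve in $Y^{(n)}$ that is not contracted in $T$ is not contracted by any projection to $Y$, so the last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\section{Further remarks} \label{sec:rem}

Neither hypothesis on $\Gamma$ in Theorem \ref{thm:main} can be dropped. In the power $C^n$ of a curve, the small diagonal dominates every factor, and a copy of one factor passes through any given point. Both have gonality $\gon(C)$. In particular, the covering gonality of $C^n$ stays bounded while its connecting gonality grows exponentially.

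Corollary \ref{cor:curves} can also be read as a restriction on covers of projective space. A variety of any dimension with a map of degree $k$ to a projective space has at most $O(\log k)$ algebraically independent maps to curves of genus $\geq2$. Products of hyperelliptic curves show that $\log_2k$ such maps can occur.

As $\irr(Y^n)$ is submultiplicative in $n$, the limit
\[ \irr_\infty(Y)=\lim_{n\to\infty}\irr(Y^n)^{1/n} \]
exists. Corollary \ref{cor:powers}(a) says that $\irr_\infty(Y)>1$ when $Y$ is of general type and of positive dimension. We end by looking at this number in two opposite situations.

\subsection{The case of a large canonical class} \label{ss:large}
When $\kappa$ is large compared to $e$, the base of the exponential is large too.

\begin{prop} \label{prop:large}
In Theorem \ref{thm:main}, suppose that $n_0=1$ and $\kappa\geq100e$. Then one can take $c=2^{\kappa/(9e)}$.
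\end{prop}

\begin{proof}
We keep the notation of the proof of the theorem. Now $\lambda=1$ and $\epsilon\geq50$. For every interval $I$, the inequality \eqref{eq:interval} gives $(e+1)k_I^2\theta_I\geq 50e-4\geq e+1$.

For $s\geq51$ we have $s^2\,2^{s/2}\leq(7/4)^s$. Lemma \ref{lemma:tail} with $u=3/4$ therefore gives $\theta_I\leq4^\nu2^{-\epsilon\nu/2}$. Hence
\[ \log_2k_I\geq\Bigl(\frac\epsilon4-1\Bigr)\nu\geq\frac{2\epsilon\nu}{9}=\frac{\kappa\nu}{9e}, \]
and it remains to sum over the intervals.
\end{proof}

For example, let $Y$ be any smooth complete intersection of $j$ quadrics, of dimension $d\geq1$, with $j\geq d+201$. Then $e=2$ and $\kappa=j-d-1$, so that
\[ 2^{(j-d-1)/18}\leq\irr_\infty(Y)\leq\deg Y=2^j. \]

\subsection{The case of curves of small genus} \label{ss:small}
The constant $c$ of Corollary \ref{cor:curves} can be computed from the proof, but it is very close to $1$, and the method does not determine $\irr_\infty(C)$. In view of \cite{CM1}, it is natural to ask whether $\irr(C^n)=2^n$ for every curve $C$ of genus $2$. For elliptic curves, assumption \eqref{eq:ass}(b) fails for every $\kappa>0$, and our argument gives no information.

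\end{document}
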